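\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[OT2,T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}\newcommand{\BR}{\mathbb{R}}
\newcommand{\CP}{\mathcal{P}}\newcommand{\CN}{\mathcal{N}}\newcommand{\CI}{\mathcal{I}}
\newcommand{\CR}{\mathcal{R}}\newcommand{\CY}{\mathcal{Y}}\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}\newcommand{\CB}{\mathcal{B}}\newcommand{\CT}{\mathcal{T}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\ct}{\mathrm{ct}}\newcommand{\la}{\lessapprox}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Cubic twists by primes]{The $2$-part of the Tate--Shafarevich group in families of cubic twists by primes}
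\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $2$-Selmer groups of the cubic and sextic twists by primes of an elliptic curve with $j$-invariant $0$. We first show that their average size is at most $7$ when the root number is $-1$. Thus for at least one sixth of the primes $p\equiv 2\bmod 9$, the rank one curve $x^3+y^3=2p$ has Tate--Shafarevich group of odd order and $\BQ(\sqrt[3]{p})$ has cyclic $2$-class group. Then we show that in a typical quadratic twist of such a family the $2$-Selmer ranks approach the Poonen--Rains distribution. This gives families of $3^\infty$-Selmer corank one in which $\Sha[2]$ is non-trivial for a set of primes of positive upper density.
\end{abstract}

\maketitle

\section{Introduction and the main results}

For a cube free integer $n\geq 3$, let $C_n$ be the elliptic curve $x^3+y^3=n$, with Weierstrass equation $y^2=x^3-432n^2$. For an odd prime $p$, put
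\[A_p=C_{2p}\ \text{ if } p\equiv 2\bmod 9,\qquad A_p=C_{2p^2}\ \text{ if } p\equiv 5\bmod 9.\]
Satg\'e \cite{satge} proved that $A_p$ has rank one. Building on \cite{CST}, Kezuka and Li \cite{KL} established the $3$-part of the Birch--Swinnerton-Dyer conjecture for $A_p$. They also showed that the finite group $\Sha(A_p)$ has even order precisely when the class group of $\BQ(\sqrt[3]{p})$ has $2$-rank at least $2$. The full Birch--Swinnerton-Dyer formula in analytic rank one has since been announced \cite{OAI1}, but it does not tell us how often the order is even. As far as we know, neither parity has been shown to occur for infinitely many $p$.

The difficulty is that the field of $2$-torsion points varies with $p$, so that the Chebotarev density theorem does not apply. When the twisting parameter runs over all integers, the $2$-Selmer group has average size $3$, by work of Ruth \cite{ruth}, Alp\"oge \cite{alpoge} and Alp\"oge, Bhargava and Shnidman \cite{ABS}. These averages give no information on a set of density zero such as the primes.

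We work in the following generality. Fix an integer $k\neq 0$ and $j\in\{1,2,4,5\}$, and put
\[E_n\colon y^2=x^3+kn^j,\qquad E_n^{(d)}\colon y^2=x^3+d^3kn^j.\]
Fix a positive integer $M$ divisible by $72$ and by every prime factor of $k$, and an integer $a>0$ prime to $M$. Let $\CP(X)$ be the set of primes $p\leq X$ with $p\equiv a\bmod M$. For square free $d$, the curves $E_p^{(d)}$ with $p\equiv a\bmod M$ and $p\nmid d$ have a common root number $\epsilon_d$ (see Lemma \ref{root}). Our first main result holds in every such family.

\begin{thm}\label{main1}
We have
\[\limsup_{X\to\infty}\frac{1}{\#\CP(X)}\sum_{p\in\CP(X)}\#\Sel_2(E_p)\leq
\begin{cases}7&\text{if }\epsilon_1=-1,\\ 11&\text{if }\epsilon_1=+1.\end{cases}\]
Moreover, if $\epsilon_1=-1$, then $\Sel_2(E_p)\simeq\BZ/2\BZ$ for at least one sixth of the primes $p\equiv a\bmod M$.
\end{thm}

Together with \cite{KL}, and with the recent proof of Sylvester's conjecture (see \cite{BT} and the work of Elkies and Yin discussed there), this gives the following.

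\begin{cor}\label{main1+}
\noindent
\begin{enumerate}
\item For at least one sixth of the primes $p$ in each of the classes $2,5\bmod 9$, the group $\Sha(A_p)$ has odd order and the $2$-part of the class group of $\BQ(\sqrt[3]{p})$ is cyclic (possibly trivial).
\item For at least one sixth of the primes $p$ in each of the classes $4,7,8\bmod 9$, we have $\Sha(C_p)[2]=0$.
\end{enumerate}
\end{cor}

Our second main result concerns the whole distribution. Let $\Pr_X(d,r)$ be the proportion of $p\in\CP(X)$ with $\dim\Sel_2(E_p^{(d)})=r$. The model of Poonen and Rains \cite{PR} predicts that it tends to $\pi_r(\epsilon_d)$, where
\[\pi_r(\epsilon)=\prod_{i\geq1}(1+2^{-i})^{-1}\prod_{i=1}^r\frac{2}{2^i-1}\quad\text{if }\epsilon=(-1)^r,\]
and $\pi_r(\epsilon)=0$ otherwise. For example, $\pi_1(-1)=0.8388\ldots$.

\begin{thm}\label{main2}
For every $r\geq0$ we have, with $d$ running over square free integers,
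\[\lim_{Y\to\infty}\limsup_{X\to\infty}\frac1Y\sum_{|d|\leq Y}\left|\Pr\nolimits_X(d,r)-\pi_r(\epsilon_d)\right|=0.\]
\end{thm}

\begin{cor}\label{main2+}
Let $m\geq 1$, and let $p$ run over the odd primes in one of the classes $2,5\bmod 9$. For a positive proportion of square free integers $d$, the quadratic twists $A_p^{(d)}$ have the following properties.
\begin{enumerate}
\item The $3^\infty$-Selmer group of $A_p^{(d)}$ has corank one for every $p\nmid d$.
\item The primes with $\Sha(A_p^{(d)})[2]\neq0$ have upper density at least $0.16$, and those with $\dim\Sha(A_p^{(d)})[2]\geq 2m$ have positive upper density.
\end{enumerate}
\end{cor}

By the converse theorem announced in \cite{OAI2}, property (1) implies that these curves have rank one and finite Tate--Shafarevich group. Our proofs use neither \cite{OAI1} nor \cite{OAI2}. We stress that Theorem \ref{main2} says nothing about any single $d$. In particular, the question raised in \cite{KL}, whether $\Sha(A_p)[2]\neq 0$ for infinitely many $p$, remains open for the untwisted curves.

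\medskip

We now describe the plan of the paper and the ideas of the proofs. Selmer elements of $E_n$ are represented by binary quartic forms whose invariant $I$ vanishes and whose invariant $J$ is proportional to $n$. We insert a count of such forms into an upper bound sieve, as Belabas and Fouvry \cite{BF} did with binary cubic forms. A level of distribution $\theta$ loses a factor $2/\theta$, which is too much for a direct argument. When the root number is $-1$, however, the excess $\#\Sel_2(E_n)-2$ is non-negative also for composite square free $n$, so it can be sieved on its own. It has mean $1$ and its non-zero values are at least $6$. Hence we need $\theta>1/3$.

In Section \ref{section2} we obtain every $\theta<2/5$. We follow \cite{ruth,alpoge,ABS} in using Heath-Brown's delta method \cite{HB}. The forms with $I=0$ and $q\mid J$ lie in lattices on which $q$ divides $I$ identically, and we apply the method to $I/q$ on these lattices. Estimating the resulting dual sum term by term stops exactly at $\theta=1/3$. We pass this point by using cancellation in sums of quadratic characters, and by a separate argument for the dual forms of discriminant zero, for which these characters are trivial. The sieve is carried out in Section \ref{section3}. In Section \ref{section4} we prove Theorem \ref{main2} with the Markov chain of Swinnerton-Dyer \cite{SD} and Klagsbrun, Mazur and Rubin \cite{KMR2}. The equidistribution needed there is supplied by our sieve bound, whose loss of a constant factor turns out to be harmless.

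\medskip

\textbf{Notation and conventions}

Densities of sets of primes are relative to the progression under discussion, and ``at least'' a given proportion refers to lower density. We write $e(x)=e^{2\pi ix}$, $c_r$ for Ramanujan's sum, $\mathbb{E}$ for an average, and $x\sim X$ for $X/2<x\leq X$. In estimates, $\varepsilon>0$ is arbitrarily small and $N$ is arbitrarily large. Let $V$ be the space of forms $f=\sum_{i=0}^4f_ix^{4-i}y^i$. The group $G=\mathrm{PGL}_2$ acts by $(gf)(x,y)=\det(g)^{-2}f((x,y)g)$, with invariants
\[I=12f_0f_4-3f_1f_3+f_2^2,\qquad J=72f_0f_2f_4+9f_1f_2f_3-27f_0f_3^2-27f_1^2f_4-2f_2^3.\]
We put $\Delta=4I^3-J^2$. For a binary form $f$, $|f|$ is the largest absolute value of a coefficient, and if $f$ is integral, $\ct(f)$ is its content. For $g\in G(\BR)$, $\|g\|$ is the larger of the operator norms of $g$ and $g^{-1}$ on $V(\BR)$.

\section{A level of distribution for binary quartic forms with $I=0$}\label{section2}

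For a place $v$ of $\BQ$, let $\mu_v=|df/dI|_v$ be the usual measure on the cone $I=0$, and put $\mu_{\rm fin}=\prod_\ell\mu_\ell$. Modulo a prime $\ell\geq5$ there are $\ell^4-1$ non-zero forms with $I=0$. Such a form has $J=0$ if and only if it is divisible by the cube of a linear form, and there are $(\ell+1)(\ell^2-1)$ of these. Hence
\begin{equation}\label{dens}
\mu_\ell(V(\BZ_\ell))=\frac{1-\ell^{-4}}{1-\ell^{-3}},\qquad
\mu_\ell\{f\in V(\BZ_\ell):\ell\nmid J(f)\}=(1-\ell^{-1})(1-\ell^{-2}).
\end{equation}
Let $\varrho(\ell)=\ell^{-1}+O(\ell^{-2})$ be the $\mu_\ell$-proportion of $V(\BZ_\ell)$ on which $\ell\mid J$, and extend $\varrho$ multiplicatively.

Fix a positive multiple $M_1$ of $6$, a function $\phi\geq0$ on $V(\BZ/M_1\BZ)$, and a smooth function $w\geq 0$ on $V(\BR)$ with compact support in $\{J\neq0\}$. In this section $q$ is always square free and prime to $M_1$. Put $\sigma_\infty=\int w\,d\mu_\infty$ and
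\[\CN_q(B,g)=\sum_{\substack{f\in V(\BZ)\\ I(f)=0,\ q\mid J(f)}}\phi(f)w(g^{-1}f/B),\qquad
\sigma=\sigma_\infty\int_{V(\widehat{\BZ})}\phi\,d\mu_{\rm fin}.\]
The invariant $J$ has size $B^3$ here. The main result of this section is the following.

\begin{thm}\label{level}
For each $\theta<2/5$ there is $\eta>0$ such that, uniformly for $\|g\|\leq B^\eta$,
\[\sum_{q\leq B^{3\theta}}\left|\CN_q(B,g)-\sigma\varrho(q)B^3\right|\ll B^{3-\eta}.\]
\end{thm}

We assume that $\|g\|\leq T\leq B$, and write $U\la U'$ for $U\ll T^{O(1)}B^\varepsilon U'$. The $G$-invariant pairing
\[[f,\xi]=\tfrac1{12}\big(I(f+\xi)-I(f)-I(\xi)\big)=f_0\xi_4+f_4\xi_0-\tfrac14(f_1\xi_3+f_3\xi_1)+\tfrac16f_2\xi_2\]
identifies the dual of $V(\BZ)$ with a sublattice $V^*\subset V(\BZ)$ of index $96$. Let $L$ run over the primitive linear forms modulo $q$, up to units. For a pair $(q,L)$ put
\[\Lambda=\{f\in V(\BZ):L^3\mid f\bmod q\},\qquad \Lambda^\perp=\{\xi\in V^*:L^2\mid \xi\bmod q\}.\]
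Changing variables so that $L=x$, we see that $\Lambda$ has index $q^3$, that its dual is $q^{-1}\Lambda^\perp$, and that $I/q$ is integral on $\Lambda$. We define
\[\CN(q,L)=\sum_{f\in\Lambda,\ I(f)=0}\phi(f)w(g^{-1}f/B),\qquad
\sigma(q,L)=\sigma_\infty\int_{\Lambda\otimes\widehat{\BZ}}\phi\,d\mu_{\rm fin}.\]

\begin{prop}\label{lattice}
For $1\leq Q\leq B^{6/5}$, we have
\[\sum_{q\sim Q}\sum_L\left|\CN(q,L)-\sigma(q,L)B^3\right|\la B^{3/2}Q^{5/4}+B^{3-3/40}.\]
\end{prop}

We recall the delta method from \cite[Theorem 1, Lemmas 5 and 9]{HB}. There is a smooth function $h$ on $\BR_{>0}\times\BR$, vanishing for $x>\max(1,2|y|)$, such that for $P>1$ and $n\in\BZ$,
\[1_{n=0}=\gamma_PP^{-2}\sum_{r\geq1}c_r(n)h(r/P,n/P^2),\qquad \gamma_P=1+O(P^{-N}).\]
For $x\ll1$ it satisfies
\begin{equation}\label{hbound}
\partial_x^m\partial_y^nh(x,y)\ll x^{-1-m-n}\left(x^N+\min\{1,(x/|y|)^N\}\right),
\end{equation}
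and $\int\beta(y)h(x,y)\,dy=\beta(0)+O(x^N)$ for any fixed $\beta\in C_c^\infty(\BR)$. We take $n=I(f)/q$ and $P=B/\sqrt q$, and apply Poisson summation on the cosets of $rM_1\Lambda$. This gives
\begin{equation}\label{poisson}
\CN(q,L)=\sum_{\xi\in\Lambda^\perp}\Sigma(\xi),\qquad
\Sigma(\xi)=\frac{\gamma_PB^3}{q^2}\sum_{r\ll P}S_r(\xi)\,\CI\left(\frac rP,\frac{g^{-1}\xi}{M_1\sqrt q}\right),
\end{equation}
where
\begin{align*}
S_r(\xi)&=\mathop{\mathbb{E}}_{f\in\Lambda/rM_1\Lambda}\phi(f)\,c_r\!\left(\frac{I(f)}q\right)e\left(\frac{[f,\xi]}{qrM_1}\right),\\
\CI(x,u)&=\int_{V(\BR)}w(f)h(x,I(f))\,e(-[f,u]/x)\,df.
\end{align*}
We need four lemmas before we can estimate \eqref{poisson}.

\begin{lem}\label{integral}
We have $\CI(x,0)=\sigma_\infty+O(\min(x,1))$, and for $u\neq0$,
\[|\CI(x,u)|+x|\partial_x\CI(x,u)|\ll (x/|u|)^{3/2}(1+|u|)^{-N}.\]
\end{lem}

\begin{proof}
We may assume $x\ll1$. Since $w$ vanishes near $0$, its integral over $I=y$ is a smooth function $\beta(y)$, and the first assertion follows. Let $U\in C_c^\infty(\BR)$ equal $1$ on $I(\mathrm{supp}\,w)$. By \eqref{hbound}, the Fourier transform $p_x(t)$ of $U(y)h(x,y)$ is $O((1+x|t|)^{-N})$. With $u'=u/x$ we have
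\[\CI(x,u)=\int p_x(t)\int w(f)e(tI(f)-[f,u'])\,df\,dt.\]
For a small constant $c>0$, the inner integral is $O((1+|u'|)^{-N})$ when $|t|\leq c|u'|$, by integration by parts. It is always $O(|t|^{-5/2})$, by Parseval's formula and the non-degeneracy of $I$. This gives the bound for $\CI$. Substituting $f=xf'$ before differentiating, we find that $x\partial_x\CI$ is a sum of two integrals of the same shape. In one, $w$ is replaced by $5w+f\cdot\nabla w$. In the other, $h$ is replaced by $x\partial_xh+2y\partial_yh$, which satisfies \eqref{hbound} for $y\ll1$. The same argument applies to both.
\end{proof}

For an integer $D\neq0$, let $m(D)$ be the largest integer whose square divides $D$.

\begin{lem}\label{expsum}
Let $\xi\in\Lambda^\perp$ and $D=I(\xi)$.
\begin{enumerate}
\item We have $\sum_{r\sim R}|S_r(\xi)|\ll(qR)^\varepsilon/R$.
\item Suppose $D\neq0$, and write $r=r_0r_1$, where $r_1$ is the largest divisor of $r$ prime to $qM_1D$. Then
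\[S_r(\xi)=S'\cdot\frac{\mu(r_1)^2}{r_1^2}\left(\frac D{r_1}\right),\qquad S'\ll r_0^{-3/2}m(D)^{1/2},\]
where $S'$ depends on $r_1$ only through its class modulo $M_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $r=r'r''$, where $r''$ is the largest divisor prime to $M_1$. Scaling $f$ by a unit does not change the Ramanujan sum. Thus by the Chinese remainder theorem, $S_r(\xi)$ is the product of $S_{r'}(\xi)$, formed with $\phi(r''f)$ in place of $\phi(f)$, and of the factors
\[s(\ell^i)=\sum_{t\in(\BZ/\ell^i)^\times}\ \mathop{\mathbb{E}}_{f\in\Lambda/\ell^i\Lambda}e\left(\frac{tI(f)+[f,\xi]}{q\ell^i}\right)\qquad(\ell^i\,\|\,r'').\]
The discriminant of $I/q$ on $\Lambda$ is a fixed multiple of $q$. Hence the first factor is $O(r'^{-3/2})$, by the standard bound for quadratic Gauss sums.

If $\ell\mid q$, take $L=x$ and write the elements of $\Lambda_\ell=\Lambda\otimes\BZ_\ell$ as $(f_0,f_1,\ell f_2,\ell f_3,\ell f_4)$. Then $I/q$ is a unit multiple of $12f_0f_4-3f_1f_3+\ell f_2^2$. Translating $f_2$ by $\ell^{i-1}$ shows that $s(\ell^i)=0$ unless $\ell\mid\xi_2$, that is, unless $\xi\in\Lambda_\ell$. If $\ell\nmid q$, then $\xi\in\Lambda_\ell$ automatically. When $\xi\in\Lambda_\ell$, we have $D'=D/(144q)\in\BZ_\ell$, and completing the square gives
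\[s(\ell^i)=\sum_t\tau(t)\,e(-t^{-1}D'/\ell^i),\qquad \tau(t)=\mathop{\mathbb{E}}_fe\big(tI(f)/(q\ell^i)\big),\]
with $t^{-1}D'$ read modulo $\ell^i$. The Gauss sum $\tau(t)$ depends only on $t\bmod\ell$ and has modulus $\ell^{-5i/2}(\ell,q)^{1/2}$. Therefore $|s(\ell^i)|\leq\ell^{-3i/2}(\ell,q)^{1/2}$, and $s(\ell^i)=0$ if $i\geq2$ and $D'$ is a unit. Evaluating the Gauss sums for $i=1$, we find $s(\ell)=\ell^{-2}\left(\frac D\ell\right)$ if $\ell\nmid q$, and $s(\ell)=-\ell^{-2}$ if $\ell\mid q$ and $D'$ is a unit. In particular, the factor $(\ell,q)^{1/2}$ is needed only when $\ell^2\mid D$, and (2) follows.

For (1), write $r=r_0r_1r_2$ with coprime factors, where $r_0$ collects the primes dividing $qM_1$, $r_1$ is square free and $r_2$ is square full. We have shown that $rS_r(\xi)\ll r_1^{-1}r_2^{-1/2}$, and there are $O((qR)^\varepsilon)$ values of $r_0\leq R$.
\end{proof}

\begin{lem}\label{character}
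For $R\geq1$ let
\[\Psi(D)=\max_{(b,M_1)=1}\ \max_{1\leq y\leq R}\ y^{-1/2}\Big|\sum_{r\leq y,\ r\equiv b\bmod M_1}\Big(\frac Dr\Big)\Big|.\]
Then $\sum_{|D|\leq U}\Psi(D)^2\ll R^\varepsilon(U+R^2)$ for $U\geq 1$.
\end{lem}

\begin{proof}
Restrict $y$ to $y\sim R'$, with $R'\leq 2R$ a power of $2$. The integers up to $y$ form a disjoint union of intervals $(2^in,2^i(n+1)]$, at most one for each $i$. Apply Cauchy's inequality, sum over all such intervals in $(0,R']$, and expand the squares. The contribution of this range is then
\[\ll R'^{-1+\varepsilon}\sum_{r,r'\leq R'\text{ odd}}\Big|\sum_{|D|\leq U}\Big(\frac D{rr'}\Big)\Big|.\]
There are $O(R'^{1+\varepsilon})$ pairs with $rr'$ a square. For the others, the inner sum is $O(R'^{1+\varepsilon})$ by the P\'olya--Vinogradov inequality.
\end{proof}

\begin{lem}\label{count}
Let $U,Z\geq1$.
\begin{enumerate}
\item A non-zero integral form $f$ of degree at most $4$ is divisible modulo $q$ by $L^2$ for $O(q^\varepsilon(q,\ct(f)))$ values of $L$.
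\item Uniformly in $D$, the sum of $\ct(f)^2$ over $f\in V(\BZ)$ with $0<|f|\leq U$ and $I(f)=D$ is $O(U^{3+\varepsilon})$.
\item There are $O(U^{3+\varepsilon}/Z)$ forms $f\in V(\BZ)$ with $|f|\leq U$, $I(f)=0$, $J(f)\neq0$ and $\gcd(f_2,f_3,f_4)\geq Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo $\ell$ there are at most two such $L$, or $\ell+1$ if $\ell\mid\ct(f)$. This gives (1). In (2), there are $O(U^3)$ forms with $f_0f_4=0$. There are $O(U^{3+\varepsilon})$ others, by fixing $f_1,f_2,f_3$ and using the divisor bound. We apply this to $f/\ct(f)$ and sum over the content. In (3), write $(f_2,f_3,f_4)=s(b_2,b_3,b_4)$ with $Z\leq s\leq U$. We have $(b_3,b_4)\neq(0,0)$, since otherwise $f_2=0$ and $J=0$. The equation $I=0$ is linear in $(f_0,f_1)$, with $O(U\gcd(b_3,b_4)/\max(|b_3|,|b_4|))$ solutions. Summing over $|b_i|\leq U/s$ gives $O(U^{3+\varepsilon}/s^2)$, and (3) follows.
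\end{proof}

\begin{proof}[Proof of Proposition \ref{lattice}]
First we treat $\xi=0$. Since $\sum_{r\mid n}c_r(u)=n1_{n\mid u}$, letting $n$ run over the factorials gives $\sigma_\infty q^{-2}\sum_rS_r(0)=\sigma(q,L)$. By Lemmas \ref{integral} and \ref{expsum}(1), we have $\sigma(q,L)\la q^{-2}$ and $\Sigma(0)-\sigma(q,L)B^3\la B^3q^{-2}/P$. Summed over $(q,L)$, this error is $\la B^2Q^{1/2}$.

Next we remove some pairs. Put $Z=B^{9/10}$. Call $(q,L)$ \emph{exceptional} if there are a primitive integral linear form $L_0$ and a divisor $q_1>Z|L_0|^4$ of $q$ such that $L$ is proportional to $L_0$ modulo $q_1$. This forces $|L_0|\leq B^{3/40}$. Over the exceptional pairs we have
\[\sum\sigma(q,L)\la\sum_{L_0}\ \sum_{q_1>Z|L_0|^4}\ \sum_{q_2\leq Q}q_1^{-2}q_2^{-1}\la Z^{-1}.\]
Given $L_0$, there is a matrix in $\mathrm{SL}_2(\BZ)$ with entries $O(|L_0|)$ taking $L_0$ to $x$. It takes a form counted by $\CN(q,L)$ to a form of size $O(TB|L_0|^4)$ whose last three coefficients are divisible by $q_1$. By Lemma \ref{count}(3), the number of forms counted by at least one exceptional pair is therefore
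\[\la\sum_{|L_0|\leq B^{3/40}}B^3|L_0|^8/Z\ll B^{3-3/20}.\]
Each of them is counted $\la\ct(f)$ times, by Lemma \ref{count}(1) and because $q\mid J(f)\neq0$. Cauchy's inequality and Lemma \ref{count}(2) now give $\sum\CN(q,L)\la B^{3-3/40}$ over the exceptional pairs.

It remains to sum $|\Sigma(\xi)|$ over the triples $(q,L,\xi)$ with $(q,L)$ not exceptional and $0\neq\xi\in\Lambda^\perp$. By the rapid decay in Lemma \ref{integral}, it suffices to treat $|\xi|\sim H$ with $1\leq H\leq TB^\varepsilon Q^{1/2}$. In this range the integral in \eqref{poisson} is $\la(rQ/BH)^{3/2}$, so Lemma \ref{expsum}(1) gives
\begin{equation}\label{trivial}
\Sigma(\xi)\la B^2Q^{-3/4}H^{-3/2}.
\end{equation}
We distinguish four cases. The last two cover all $\xi$ with $\Delta(\xi)=0$.

(i) Suppose $\Delta(\xi)\neq0$ and $D=I(\xi)\neq0$. Define $\Psi$ using a large constant multiple $R$ of $BQ^{-1/2}$. Detecting by M\"obius inversion the conditions that $r_1$ be square free and prime to $q$, we obtain
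\[\sum_{\substack{r_1\leq y,\ (r_1,q)=1\\ r_1\equiv b\bmod M_1}}\mu(r_1)^2\Big(\frac D{r_1}\Big)\la y^{1/2}\Psi(D)\qquad(y\leq R).\]
We insert Lemma \ref{expsum}(2) into \eqref{poisson}. There are $O(B^\varepsilon)$ choices of $r_0$, of $b$ and of a dyadic range $r_1\sim R_1$. For each choice, partial summation and Lemma \ref{integral} bound the sum over $r_1$ by
\[\la r_0^{-3/2}m(D)^{1/2}\cdot R_1^{-2}\left(\frac{r_0R_1Q}{BH}\right)^{3/2}\cdot R_1^{1/2}\Psi(D).\]
Hence $\Sigma(\xi)\la B^{3/2}Q^{-1/2}H^{-3/2}m(D)^{1/2}\Psi(D)$. Since $q\mid\Delta(\xi)$, Lemma \ref{count}(1) and (2) show that each $D\ll H^2$ arises from $\la H^3$ triples. Also $\sum_Dm(D)\la H^2$. By Cauchy's inequality and Lemma \ref{character}, the total is
\[\la B^{3/2}Q^{-1/2}H^{5/2}(H+BQ^{-1/2})\la B^{3/2}Q^{5/4}+B^{5/2}Q^{1/4}.\]

(ii) Suppose $\Delta(\xi)\neq0$ and $I(\xi)=0$. Again there are $\la H^3$ triples, and by \eqref{trivial} they contribute $\la B^2$.

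(iii) Suppose $\xi=m\psi^2$, with $m\in\BZ$ and $\psi$ a primitive quadratic form. For each $m$ there are $O((H/|m|)^{3/2})$ forms $\psi$, and for each of these there are $\la\sum_{q\sim Q}(q,m)\la Q$ pairs $(q,L)$. By \eqref{trivial}, the contribution is $\la B^2Q^{1/4}$.

(iv) Suppose $\xi=L_0^2\psi$, with $L_0$ a primitive linear form and $\psi$ an integral quadratic form of non-zero discriminant. Then $|\psi|\ll H/|L_0|^2$. Write $q=q_1q_2$, where $q_1$ collects the primes modulo which $L$ is proportional to $L_0$. As $(q,L)$ is not exceptional, $q_1\leq Z|L_0|^4$. Modulo $q_2$ we have $L^2\mid\psi$, so $q_2$ divides the discriminant of $\psi$, and there are $\la\ct(\psi)$ choices for $q_2$ and $L\bmod q_2$. The number of triples is thus
\[\la\sum_{|L_0|\ll H^{1/2}}Z|L_0|^4\,(H/|L_0|^2)^3\la ZH^3,\]
and by \eqref{trivial} they contribute $\la B^2Z$.

Since $Q\leq B^{6/5}$, all these terms other than $B^{3/2}Q^{5/4}$ are at most $B^{3-3/40}$.
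\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
A non-zero form modulo $\ell$ has at most one triple root, while the zero form is divisible by all $\ell+1$ cubes $L^3$. Hence for $I(f)=0$,
\begin{equation}\label{incl}
1_{q\mid J(f)}=\sum_{mq'=q}\mu(m)\,m\,1_{m\mid\ct(f)}\sum_{L\bmod q'}1_{L^3\mid f\bmod q'}.
\end{equation}
Integrating this gives $\sigma\varrho(q)=\sum_{mq'=q}\mu(m)m^{-2}\sum_L\sigma(q',L)$. Let $\eta_1>0$ be small. The terms with $m>B^{\eta_1}$ contribute $\la B^{-\eta_1}$ to this expression, even after summing absolute values over $q$. Their contribution to the sums $\CN_q$ is $\la\sum\ct(f)$, taken over $|f|\ll TB$ with $I(f)=0$ and $\ct(f)>B^{\eta_1}$. This is $\la B^{3-\eta_1}$ by Lemma \ref{count}(2). For $m\leq B^{\eta_1}$ we apply Proposition \ref{lattice} with $B/m$ and $\phi(mf)$ in place of $B$ and $\phi(f)$. Only finitely many functions $\phi(mf)$ occur, and they give the same $\sigma(q',L)$. The total error is
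\[\la B^{3-\eta_1}+B^{2\eta_1}\big(B^{3/2+15\theta/4}+B^{3-3/40}\big).\]
As $15\theta/4<3/2$, it suffices to take $\eta_1$, and then $\eta$, small enough.
\end{proof}

\section{The average size of the $2$-Selmer group of $E_p$}\label{section3}

In this section we prove Theorem \ref{main1}. With Section \ref{section4} in mind, we allow more general local conditions. Let $\delta=(\delta_v)$ be a family of classes $\delta_v\in\BQ_v^\times/\BQ_v^{\times2}$, almost all trivial. We write $\Sel(E_n,\delta)$ for the group of classes in $H^1(\BQ,E_n[2])$ which lie, at each place $v$, in the Kummer image of the twist $E_n^{(\delta_v)}$.

Let $S$ be a finite set of primes $q\equiv2\bmod3$ with $q\nmid6k$ and $\delta_q=1$. For $q\in S$ not dividing $n$, the local Kummer image has order $\#E_n(\BQ_q)[2]=2$. Given a class $\alpha$, define $s_\alpha\in\{\pm1\}^S$ by $s_\alpha(q)=1$ if and only if $\alpha$ is trivial at $q$. Fix $s\in\{\pm1\}^S$ and put
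\[\CR(n)=\#\{\alpha\in\Sel(E_n,\delta):\alpha\neq0,\ s_\alpha=s\}.\]

\begin{thm}\label{sieve}
We have $\displaystyle\limsup_{X\to\infty}\frac1{\#\CP(X)}\sum_{p\in\CP(X)}\CR(p)\leq10\cdot2^{-\#S}$.
\end{thm}

We first record the facts on root numbers used above.

\begin{lem}\label{root}
Let $d$ be square free. The root number $\epsilon_d$ of $E_n^{(d)}$ is the same for all square free $n>1$ with $n\equiv a\bmod M$ and $(n,d)=1$. For these $n$ we have $(-1)^{\dim\Sel_2(E_n^{(d)})}=\epsilon_d$.
\end{lem}

\begin{proof}
For $\ell\mid M$, the ratio $n/a$ is a sixth power in $\BQ_\ell$, so the curve over $\BQ_\ell$ does not depend on $n$. By \cite[Proposition 2]{rohrlich}, the local root number is $\left(\frac{-1}\ell\right)$ for $\ell\mid d$ with $\ell\nmid M$. For $\ell\mid n$ it is $\left(\frac{-1}\ell\right)$ or $\left(\frac{-3}\ell\right)$ according as $j$ is odd or even, and the product over $\ell\mid n$ depends only on $n\bmod12$. The curve has no rational $2$-torsion, so the last assertion is the $2$-parity theorem \cite{monsky}.
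\end{proof}

In proving Theorems \ref{main1} and \ref{sieve}, we are free to enlarge $M$ and split the progression. So we assume that $M$ is divisible by the primes in $S$ and by those with $\delta_\ell\neq1$.

We recall the classical description of $2$-descent (see \cite{BSD}, \cite{CF} and \cite[\S3]{BS}). For $b\neq0$, let $\CY_b\subset V$ be defined by $I=0$ and $J=-27b$. It is a homogeneous space for $G$, and the stabiliser of $x^3y+by^4$ is $E[2]$, where $E$ is the curve $y^2=x^3+b$. Over a field $F$ of characteristic zero, the $G(F)$-orbits on $\CY_b(F)$ correspond to the kernel of $H^1(F,E[2])\to H^1(F,G)$. The trivial class corresponds to the forms with a linear factor. The Kummer image of $E^{(u)}$ lies in this kernel, and corresponds to the forms for which $z^2=uf(x,y)$ is soluble. If $F=\BQ_\ell$ with $\ell\geq5$ and $b\in\BZ_\ell$, every orbit in the Kummer image of $E$ contains an integral form.

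As in \cite{ABS}, we reduce to a family which is linear in $n$. Scaling by $u$ maps $\CY_b$ to $\CY_{u^3b}$. The covariant $\mathsf H(f)=(f_{xy}^2-f_{xx}f_{yy})/36$ takes $x^3y+by^4$ to $x^4/4-2bxy^3$, and takes the latter to $b(x^3y+by^4)$. Hence $\mathsf H$ is an isomorphism $\CY_b\to\CY_{b^2}$ with inverse $\mathsf H/b$, and it preserves the property of having a linear factor. Let $\kappa=k$ or $k^2$ according as $j\equiv1$ or $2\bmod3$. We obtain a $G$-equivariant isomorphism over $\BZ[1/Mn]$,
\[\Phi\colon\CY_{\kappa n}\to\CY_{kn^j},\qquad \Phi(f)=n^{(j-1)/3}f\ \text{ or }\ k^{-1}n^{(j-2)/3}\mathsf H(f).\]
We put $n(f)=-J(f)/(27\kappa)$.

Let $\omega$ generate the invariant top forms on $G$ over $\BZ$. For the associated Haar measures, $G(\BZ_\ell)$ has volume $1-\ell^{-2}$, and the standard fundamental domain $\CF$ for $G(\BZ)\backslash G(\BR)$ has volume $2\zeta(2)$.

For $\ell\mid M$, let $\Omega_\ell$ be the set of $f\in V(\BQ_\ell)$ with $I(f)=0$ and $n(f)\in a+M\BZ_\ell$ such that the class of $\Phi(f)$ satisfies the conditions imposed at $\ell$ by $\delta$ and $s$. Each such $n(f)$ has the form $au^6$ with $u\in\BZ_\ell^\times$, and scaling $f$ by $u^2$ multiplies $\Phi(f)$ by a square. Thus $\Omega_\ell$ is open in the cone, and is obtained by such scalings from finitely many orbits in $\CY_{\kappa a}(\BQ_\ell)$. Take a $G(\BZ_\ell)$-stable compact open subset of $\Omega_\ell$ meeting every orbit in it, and divide its characteristic function by its orbital integral. Up to a constant factor, this gives a $G(\BZ_\ell)$-invariant, locally constant, compactly supported function $\phi_\ell\geq0$ on the cone such that
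\[\int_{G(\BQ_\ell)}\phi_\ell(gf)\,dg=(1-\ell^{-2})1_{\Omega_\ell}(f).\]
Multiplying $\kappa$ by a power of $M^3$ and rescaling $\Phi$ accordingly, we may assume that each $\phi_\ell$ is supported in $V(\BZ_\ell)$. Then $\phi=\prod_{\ell\mid M}\phi_\ell$ comes from a function on $V(\BZ/M_1\BZ)$, for some power $M_1$ of $M$.

Fix a non-zero $W\in C_c^\infty(\BR_{>0})$ with $W\geq0$. There is a single real orbit for each value of $n$. So in the same way we find $w$ as in Section \ref{section2} whose orbital integral at a form $f$ on the cone is $W(n(f))$.

\begin{lem}\label{mass}
For these $\phi$ and $w$, we have
\[2\zeta(2)\,\sigma\prod_{\ell\nmid M}\frac{1-\varrho(\ell)}{1-\ell^{-1}}=\frac{2^{1-\#S}}M\int W.\]
\end{lem}

\begin{proof}
The group $G\times\mathbb{G}_m$ acts transitively on the variety $\{I=0,J\neq0\}$, and both $df/dI$ and $dJ$ are $G$-invariant and homogeneous of degree $3$. Hence every orbit map pulls $df/dI$ back to $c\,\omega\wedge dJ$, for an absolute constant $c\in\BQ^\times$ (compare \cite[\S3.4]{BS}). We may assume that $M$ was chosen divisible by the primes occurring in $c$. For $v\mid M\infty$, the number of permitted orbits with given $n$, divided by the order of the stabiliser, is
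\[\#\big(E_a^{(\delta_v)}(\BQ_v)/2\big)\big/\#E_a(\BQ_v)[2]=|2|_v^{-1},\]
or half of this if $v\in S$. Since $\prod_{v\mid M\infty}|27c\kappa/2|_v=1$, we obtain
\[\sigma_\infty\prod_{\ell\mid M}\int\phi_\ell\,d\mu_\ell=\frac{2^{-\#S}}{M}\prod_{\ell\mid M}(1-\ell^{-2})\int W.\]
By \eqref{dens}, each $\ell\nmid M$ contributes the factor $1-\ell^{-2}$.
\end{proof}

We now introduce Selberg's weights. Fix $0<\theta<2/5$ and a real function $F\in C_c^\infty(\BR)$ with $F(0)=1$ and $F(t)=0$ for $t\geq1$. Put $z=X^{\theta/2}$ and
\[\lambda_m=1_{(m,M)=1}\,\mu(m)F\Big(\frac{\log m}{\log z}\Big),\qquad\nu(n)=\Big(\sum_{m\mid n}\lambda_m\Big)^2.\]
For any multiplicative $\varrho'$ with $0\leq\varrho'(\ell)<1$ and $\varrho'(\ell)=\ell^{-1}+O(\ell^{-2})$, we have the standard formula
\begin{equation}\label{selberg}
\sum_{m,m'}\lambda_m\lambda_{m'}\varrho'(\mathrm{lcm}(m,m'))=(1+o(1))\frac{M\int_0^1F'^2}{\varphi(M)\log z}\prod_{\ell\nmid M}\frac{1-\varrho'(\ell)}{1-\ell^{-1}}.
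\end{equation}
Indeed, the proof by Fourier inversion in \cite[Lemma 4.1]{polymath} applies. The Euler product which occurs is $\prod_{\ell\nmid M}(1-\varrho'(\ell)(\ell^{-s_1}+\ell^{-s_2}-\ell^{-s_1-s_2}))$. It equals $\zeta(1+s_1+s_2)/\zeta(1+s_1)\zeta(1+s_2)$ times a bounded continuous function on $\mathrm{Re}\,s_i\geq0$, whose value at the origin is $M/\varphi(M)$ times the product in \eqref{selberg}.

\begin{prop}\label{weighted}
Put $\CM=X\int W\int_0^1F'^2/(\varphi(M)\log z)$. With $n$ running over the square free integers $n\equiv a\bmod M$, we have
\begin{enumerate}
\item $\sum_nW(n/X)\nu(n)=(1+o(1))\CM$, and
\item $\sum_nW(n/X)\nu(n)\CR(n)\leq(2^{1-\#S}+o(1))\CM$.
\end{enumerate}
\end{prop}

\begin{proof}
For square free $q\leq z^2$ prime to $M$, the elementary count of square free integers gives
\[\sum_{q\mid n}W(n/X)=\frac{X\int W}{M}\prod_{\ell\nmid M}(1-\ell^{-2})\prod_{\ell\mid q}\frac1{\ell+1}+O(X^{1/2+\varepsilon}).\]
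Thus (1) follows from \eqref{selberg} with $\varrho'(\ell)=1/(\ell+1)$.

For (2), put $B=X^{1/3}$, and let $\alpha$ be counted by $\CR(n)$ with $n>1$. By the Hasse principle for $H^1(\BQ,G)$, it comes via $\Phi$ from a $G(\BQ)$-orbit $O\subset\CY_{\kappa n}(\BQ)$. The forms in $O$ have trivial stabiliser in $G(\BQ)$ and no rational linear factor, and they lie in $\Omega_\ell$ for $\ell\mid M$. For $\ell\nmid M$ they are $G(\BQ_\ell)$-equivalent to integral forms. This was recalled above for $\ell\nmid n$, and for $\ell\mid n$ it holds because $H^1(\BQ_\ell,E_n[2])=0$. As $G$ has class number one, $\CF\times G(\widehat\BZ)$ is a fundamental domain for $G(\BQ)$ in the adelic group. Unfolding, we see that
\[\int_\CF\sum_{f\in O\cap V(\BZ)}\phi(f)w(g^{-1}f/B)\,dg\]
is the product of the local orbital integrals divided by the volume of $G(\widehat\BZ)$. This is at least $W(n/X)$. Since $\nu\geq0$, the sum in (2) is at most
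\begin{equation}\label{unfold}
\int_\CF\sum_f\nu(n(f))\,\phi(f)\,w(g^{-1}f/B)\,dg,
\end{equation}
where $f$ runs over the integral forms with $I(f)=0$ and $f_0f_4\neq0$.

Take $\eta$ as in Theorem \ref{level}. We treat the region $\|g\|>B^\eta$ as in \cite{alpoge}. In Iwasawa coordinates on $\CF$, with torus part $\mathrm{diag}(t^{-1},t)$, the measure in $t$ is $t^{-3}dt$ and $\|g\|\asymp t^4$. The forms which occur satisfy $f_i\ll Bt^{2i-4}$, so $f_0\neq0$ forces $t\ll B^{1/4}$. There are then $O(B^3)$ choices of $(f_1,f_2,f_3)$, each leaving $O(B^\varepsilon)$ choices of $(f_0,f_4)$. As $\nu(n)\ll B^\varepsilon$, this region contributes $O(B^{3-\eta/2+\varepsilon})$.

For $\|g\|\leq B^\eta$, we drop the condition $f_0f_4\neq0$ and expand $\nu$. The integrand in \eqref{unfold} becomes $\sum\lambda_m\lambda_{m'}\CN_q(B,g)$, where $q=\mathrm{lcm}(m,m')\leq B^{3\theta}$ and each $q$ occurs $O(B^\varepsilon)$ times. Theorem \ref{level}, formula \eqref{selberg} and Lemma \ref{mass} now give (2).
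\end{proof}

\begin{proof}[Proof of Theorems \ref{sieve} and \ref{main1} and Corollary \ref{main1+}]
We have $\nu(p)=1$ for primes $p>z$. By the prime number theorem,
\[\CM=(1+o(1))\,\frac2\theta\int_0^1F'^2\cdot\sum_{p\equiv a\bmod M}W(p/X),\]
and we can make $\frac2\theta\int_0^1F'^2$ as close to $5$ as we please. Let $W$ approximate the characteristic function of $[1,2]$ from above, and sum over dyadic ranges. Then Proposition \ref{weighted}(2) gives Theorem \ref{sieve}.

Now take $\delta$ trivial and $S$ empty, so that $\CR(n)=\#\Sel_2(E_n)-1$. We obtain the bound $11$. If $\epsilon_1=-1$, Lemma \ref{root} shows that $\CR(n)-1\geq0$ for every square free $n>1$ in the progression. Subtracting (1) from (2) in Proposition \ref{weighted} and discarding the composite $n$, we get
\[\sum_{p\equiv a\bmod M}W(p/X)\big(\#\Sel_2(E_p)-2\big)\leq(1+o(1))\CM.\]
So the average of $\#\Sel_2(E_p)-2$ is at most $5+o(1)$. Each non-zero term is at least $6$, and Theorem \ref{main1} follows.

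The curves in Corollary \ref{main1+} belong to the families $(k,j)=(-27,2)$, $(-27,4)$ and $(-432,2)$. They have root number $-1$ and positive rank by \cite{satge,KL,BT}. Hence $\Sha[2]=0$ whenever the $2$-Selmer group has order $2$. The assertion on class groups then follows from \cite[Theorem 1.3]{KL}.
\end{proof}

\section{Non-trivial $\Sha[2]$ in quadratic twists of the family}\label{section4}

We turn to Theorem \ref{main2} and Corollary \ref{main2+}. Here $M$ is again the modulus fixed in the introduction. We begin with the known effect of twisting at one prime.

\begin{lem}\label{step}
Let $q\equiv2\bmod3$ be a prime not dividing $6kp$. Suppose that $\delta$ and $\delta'$ differ only at $q$, where $\delta_q=1$ and $\delta'_q$ has odd valuation. Then $\Sel(E_p,\delta')$ does not depend on the choice of $\delta_q'$. Its dimension is one more than that of $\Sel(E_p,\delta)$ if every element of $\Sel(E_p,\delta)$ is trivial at $q$, and one less otherwise.
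\end{lem}

\begin{proof}
Each $H^1(\BQ_v,E_p[2])$ carries a non-degenerate quadratic form for which the Kummer images of all quadratic twists are maximal isotropic (\cite[\S4]{PR}, \cite[Lemma 5.2]{KMR1}). At $q$ the space has dimension $2$, so it has exactly two isotropic lines. One is the Kummer image of $E_p$. The image for a ramified twist meets it trivially \cite[Lemma 2.11]{MR}, and so is the other. By global duality \cite[Theorem 4.14]{PR}, the Selmer group with no condition at $q$ maps onto a maximal isotropic subspace, that is, onto one of the two lines. The lemma follows.
\end{proof}

Let $\CT$ be the Markov operator on the non-negative integers which sends $r$ to $r+1$ with probability $2^{-r}$, and to $r-1$ otherwise. It interchanges the probability distributions $\pi(+1)$ and $\pi(-1)$, and $\CT^2$ is irreducible and aperiodic on each parity class (see \cite{SD,KMR2}). Let $\mathfrak m$ be a distribution supported on $(-1)^r=\epsilon$ with $\sum2^r\mathfrak m(r)\leq12$. The convergence theorem for Markov chains gives
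\begin{equation}\label{mix}
\big\|\CT^t\mathfrak m-\pi((-1)^t\epsilon)\big\|_1\leq\varepsilon_t,
\end{equation}
where $\varepsilon_t\to0$ as $t\to\infty$, independently of $\mathfrak m$.

As in the work of Smith \cite{smith}, we group the integers $d$ into product sets. By a \emph{box} of length $t$ and width $K$ we mean a set $\CB=\{d_0q_1\cdots q_t:q_i\in S_i\}$ of the following kind. The integer $d_0$ is square free. The $S_i$ are disjoint finite sets, each consisting of at least $K$ primes $q\equiv2\bmod3$ which do not divide $Md_0$. Finally, for each $i$ and each $\ell\mid Md_0$, the primes in $S_i$ have the same class in $\BQ_\ell^\times/\BQ_\ell^{\times2}$.

\begin{prop}\label{box}
For such a box we have, with an absolute implied constant,
\[\limsup_{X\to\infty}\ \mathop{\mathbb{E}}_{d\in\CB}\left|\Pr\nolimits_X(d,r)-\pi_r(\epsilon_d)\right|^2\ll\varepsilon_t+tK^{-1/2}.\]
\end{prop}

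\begin{proof}
For $d\in\CB$ and $0\leq i\leq t$, define $\delta^i$ by $\delta^i_v=d$ for $v\mid Md_0\infty$, by $\delta^i_q=q$ for $q\in\{q_1,\ldots,q_i\}$, and by $\delta_v^i=1$ elsewhere. By the definition of a box, $\delta^i$ depends only on $q_1,\ldots,q_i$. We discard the finitely many $p$ dividing a member of $\CB$. An unramified twist does not change the Kummer image at an odd prime of good reduction, and $H^1(\BQ_p,E_p[2])=0$. With Lemma \ref{step}, this shows that $\Sel(E_p,\delta^t)=\Sel_2(E_p^{(d)})$.

Choose $p,p'\in\CP(X)$ and $q_i\in S_i$ uniformly and independently. Let $r_i$ and $r_i'$ be the dimensions of $\Sel(E_p,\delta^i)$ and $\Sel(E_{p'},\delta^i)$. Fix $i\geq 1$ and condition on $p,p',q_1,\ldots,q_{i-1}$. Let $\alpha$ and $\alpha'$ run over $\Sel(E_p,\delta^{i-1})$ and $\Sel(E_{p'},\delta^{i-1})$. By Lemma \ref{step}, the event $r_i=r_{i-1}+1$ has characteristic function $2^{-r_{i-1}}\sum_\alpha s_\alpha(q_i)$, and similarly for $r_i'$. So the probabilities of these two events and of their intersection differ from $2^{-r_{i-1}}$, $2^{-r'_{i-1}}$ and $2^{-r_{i-1}-r'_{i-1}}$ by at most
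\[\beta=\sum_{(\alpha,\alpha')\neq(0,0)}|\langle s_\alpha,s_{\alpha'}\rangle|,\qquad\text{where }\ \langle s,s'\rangle=\mathop{\mathbb{E}}_{q\in S_i}s(q)s'(q).\]
We now average over $p$ and $p'$. By Theorem \ref{sieve}, the mean number of $\alpha\neq0$ with a given sign vector in $\{\pm1\}^{S_i}$ is at most $(10+o(1))2^{-\#S_i}$, and likewise for $\alpha'$. For fixed $s'$, the mean of $|\langle s,s'\rangle|$ over all $s$ is at most $K^{-1/2}$, by Cauchy's inequality. Since $p$ and $p'$ are independent,
\[\mathbb{E}\,\beta\leq(10+10+100+o(1))K^{-1/2}.\]

Markov operators do not increase the $\ell^1$-norm. Hence the law of $(r_t,r_t')$ is within $O(tK^{-1/2})+o(1)$ of $\CT^t\mathfrak m\otimes\CT^t\mathfrak m$, where $\mathfrak m$ is the law of $r_0$. Theorem \ref{sieve} gives $\sum2^r\mathfrak m(r)\leq11+o(1)$. Lemmas \ref{root} and \ref{step} give $(-1)^{r_0+t}=\epsilon_d$, where the left side does not depend on $d$ and the right side does not depend on $p$. Both sides are therefore constant, and \eqref{mix} applies. It remains to note that the means of $\Pr_X(d,r)$ and $\Pr_X(d,r)^2$ over $\CB$ are, up to $o(1)$, the probabilities of $r_t=r$ and of $r_t=r_t'=r$.
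\end{proof}

\begin{lem}\label{cover}
Fix $t$ and $K$. All but $o(Y)$ of the square free integers in $[-Y,Y]$ can be partitioned into boxes of length $t$ and width $K$.
\end{lem}

\begin{proof}
Put $u=1+(\log Y)^{-2}$ and $y=\exp((\log\log Y)^2)$. We call the intervals $(yu^i,yu^{i+1}]$ with $i\geq0$ cells. All but $o(Y)$ of our integers $d$ satisfy the following conditions:
\begin{itemize}
\item $|d|\leq Yu^{-t}$, and $d$ has at most $2\log\log Y$ prime factors;
\item $d$ has at least $t$ prime factors $q>y$ with $q\equiv2\bmod3$;
\item no two prime factors of $d$ lie in the same cell.
\end{itemize}
The conditions on numbers of prime factors follow from the Tur\'an--Kubilius inequality. The last fails for $O(Y(\log Y)^{-4})$ integers in each of $O((\log Y)^3)$ cells.

For such a $d$, let $q_1,\ldots,q_t$ be its $t$ largest prime factors congruent to $2$ modulo $3$, and write $d=d_0q_1\cdots q_t$. Let $S_i$ consist of the primes in the cell of $q_i$ which have the same square class as $q_i$ at every $\ell\mid Md_0$. Every member of $d_0S_1\cdots S_t$ lies in $[-Y,Y]$ and leads to the same $d_0$ and $S_i$. So any two of these sets are equal or disjoint.

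Finally, we count the $d$ with $\#S_i<K$ for some $i$. If $q_i$ lies in the cell with left end point $x$, there are $O(Y/x)$ choices for $d/q_i$, and this determines $d_0$. The primes of the cell fall into $O((\log Y)^2)$ classes, so $O(K(\log Y)^2)$ of them lie in classes with fewer than $K$ elements. Summing over the cells gives $O(Y(\log Y)^4/y)=o(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} and Corollary \ref{main2+}]
By Lemma \ref{cover}, Proposition \ref{box} and Cauchy's inequality, the upper limit in $Y$ of the expression in Theorem \ref{main2} is $O((\varepsilon_t+tK^{-1/2})^{1/2})$. We let $K\to\infty$ and then $t\to\infty$. This proves the theorem.

For the corollary we have $k=-27$ and $j=2$ or $4$, and the odd primes in question fill four classes modulo $M=72$. Take $d\equiv11\bmod24$. As $p^2$ is a sixth power in $\BQ_2$, the proof of Lemma \ref{root} shows that the root number of $A_p^{(d)}$ is a constant multiple of $\left(\frac{-1}{|d|}\right)$, the same on all four classes. This symbol is $-1$ for $d>0$ and $+1$ for $d<0$. We fix the sign of $d$ so that the root number is $-1$.

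Consider the fields $\BQ(\sqrt d)$ and $\BQ(\sqrt{-3d})$. By the Davenport--Heilbronn theorem with local conditions \cite[Corollary 4]{BV}, the $3$-torsion in the class group of the imaginary one has mean order $2$. So it is trivial for at least half of our $d$, and by Scholz's reflection theorem the same then holds for the real one. Let $d$ have this property, and let $p\nmid d$.

The curve $A_p^{(d)}$ has a rational $3$-isogeny. Its kernel and the kernel of its dual are the twists of $\mu_3$ by the two fields. By Kummer theory, the two isogeny Selmer groups embed into the minus parts of $\mathcal O[1/6dp]^\times/3$, where $\mathcal O$ runs over the two rings of integers. The dimension of each minus part is the number of places dividing $6dp\infty$ which split in the field. No prime dividing $6d$ splits in either field, while $p$ and $\infty$ each split in exactly one. Hence $\dim\Sel_3(A_p^{(d)})\leq2$. The $3^\infty$-Selmer corank is odd by the $3$-parity theorem \cite{DD}, so it equals one. This proves (1).

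In particular, $A_p^{(d)}$ has rank at most one. It has no rational $2$-torsion, so
\[\dim\Sha(A_p^{(d)})[2]\geq\dim\Sel_2(A_p^{(d)})-1.\]
Theorem \ref{main2} also holds for the union of the four classes. By Fatou's lemma, for fixed $r$ and $\varepsilon>0$ we therefore have $\liminf_X|\Pr_X(d,r)-\pi_r(-1)|<\varepsilon$ for all our $d$ outside a set of density zero. We apply this with $r=1$ and $\varepsilon=0.001$, noting that $1-\pi_1(-1)>0.161$, and with $r=2m+1$ and $\varepsilon=\pi_{2m+1}(-1)/2$. This gives (2).
\end{proof}

\end{document}
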